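\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\im}{im}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\tExt}{\widehat{\Ext}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathbb S}

\title{Finite $F$-representation type and differential operators on cubic hypersurfaces}
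\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in large characteristic, the homogeneous coordinate ring of a smooth cubic hypersurface of dimension at least five never has finite $F$-representation type. These rings are strongly $F$-regular isolated singularities, and it follows that their rings of differential operators are not simple. The proof identifies stable homomorphisms between Frobenius pushforwards with differential operators of small order. These operators are controlled by the lack of positivity of the tangent bundle.
\end{abstract}

\section{Introduction}

A graded ring $R$ of characteristic $p>0$ has \emph{finite $F$-representation type} (FFRT) if the modules $F^e_*R$, $e\geq0$, have only finitely many indecomposable summands up to isomorphism and shift. Smith and Van den Bergh introduced this notion in order to study the ring $D_R$ of differential operators. They proved that $D_R$ is simple if $R$ is strongly $F$-regular and has FFRT \cite[Theorem~4.2.1]{SVdB}.

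Let $R$ be the homogeneous coordinate ring of a smooth Fano hypersurface. Two questions arise:
\begin{enumerate}
\item When does $R$ have FFRT?
\item When is $D_R$ a simple ring?
\end{enumerate}
Quadrics have FFRT, so the first case to consider is that of cubics. Mallory \cite[Section~1]{Mal23} records (1) as unknown already for the Fermat cubic surface.

\begin{rem}
FFRT is known to fail for many two-dimensional graded rings that are not log terminal \cite{HO}, and for a strongly $F$-regular hypersurface of Singh and Swanson \cite[Remark~3.4]{TT}. The closest work to ours is \cite{Mal23}, which rules out FFRT for many Calabi--Yau varieties and complete intersections of general type by showing that $D_R$ has no elements of negative degree. That obstruction is unavailable for Fano varieties, because strongly $F$-regular graded rings of positive dimension always have such operators \cite[Theorem~2.2]{Smi}.
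\end{rem}

We answer both questions for all smooth cubics of dimension at least five, in large characteristic.

\begin{thm}\label{main}
For each $N\geq7$ there is an integer $p_0(N)$ with the following property. Let $\Bbbk$ be algebraically closed of characteristic $p>p_0(N)$, let $f\in\Bbbk[x_1,\dots,x_N]$ define a smooth cubic $X\subset\PP^{N-1}$, and let $R=\Bbbk[x_1,\dots,x_N]/(f)$. Then $F^e_*R$ has at least $2^{e-1}/N$ indecomposable summands, no two of which are isomorphic up to shift. In particular, $R$ does not have FFRT.
\end{thm}

\begin{cor}\label{notsimple}
Each ring $R$ in Theorem~\ref{main} is strongly $F$-regular, but $D_R$ is not a simple ring.
\end{cor}

No generality assumption is made on $f$. We do not treat cubics of dimension at most four, and we give no explicit value for $p_0(N)$; see Remark~\ref{limits}.

In characteristic $0$, differential operators on $R$ are governed by the sections of twists of $\Sym^lT_X$ \cite{Hsi}. The vanishing of $H^0(X,\Sym^lT_X)$ for $l>0$ is proved for cubic surfaces in \cite{Mal21}, and for all cubics of dimension at least two in \cite{HLS}. We use the following stronger statement.

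\begin{thm}[{\cite[Theorem~1.4]{HLS}}]\label{hls}
If $X$ is a smooth complex hypersurface of dimension at least $2$ and degree at least $3$, then $\cO_{\PP(T_X)}(1)$ is not pseudoeffective.
\end{thm}

In characteristic $p$ this controls only the operators of order less than $p$. Our first step (Theorem~\ref{first}) shows that in bounded degrees these account for all maps between first Frobenius pushforwards, modulo maps that factor through free modules. Our second step (Theorem~\ref{linear}) shows that a differential operator between suitable Frobenius summands has a well-defined linear part. Together they let us recover a summand $M$ from one indecomposable summand of $F_*M$, and the theorem follows by iteration.

Sections~\ref{mf} and \ref{ops} contain background on matrix factorizations and differential operators. Sections~\ref{symbols} and \ref{polar} study symbols of operators of order near $2p$, by restricting them to polar surfaces and threefolds of $X$. The first step is carried out in Section~\ref{push}, and the second in Sections~\ref{twist} and \ref{between}. Section~\ref{proofs} completes the proofs.

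\section{Frobenius summands and matrix factorizations}\label{mf}

Throughout, $N\geq7$, $S=\Bbbk[x_1,\dots,x_N]$, and $f,R,X$ are as in Theorem~\ref{main}. We write $f_i=\partial f/\partial x_i$ and $\fm=(x_1,\dots,x_N)$. Modules are graded, and maps have degree $0$ unless we say otherwise. The sheaf on $X$ associated to $M$ is $\cM$, and $\Gamma_*$ denotes the sum of the sections of all twists.

Many statements involve an arbitrary constant $C$. The word ``bounded'' and the symbol $O(1)$ refer to bounds depending only on $N$ and $C$. We always take $p$ large in terms of $N$ and $C$. Only finitely many values of $C$, all depending only on $N$, are used in the end.

We recall some facts from \cite{Eis,Buc}; for the matrix factorization of $F^e_*R$ see also \cite{AK}. A maximal Cohen--Macaulay (MCM) $R$-module $M$ has a minimal $S$-resolution $0\to G_1\to G_0\to M\to0$. This extends to a matrix factorization $G_\bullet$ with $G_{s+2}=G_s(-3)$, and $\bar G_\bullet=G_\bullet\otimes_SR$ is a complete resolution of $M$. In particular we have exact sequences
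\begin{equation}\label{four}
\begin{gathered}
0\to M(-3)\to\bar G_1\to\bar G_0\to M\to0,\\
0\to M\xrightarrow{\iota}\bar G_{-1}\to\bar G_{-2}\to M(3)\to0.
\end{gathered}
\end{equation}
For a bounded complex $E$, set $\tExt^s(M,E)=H^s\Hom(\bar G_\bullet,E)$. Then
\[
\tExt^s(M,E)=\tExt^{s-2}(M,E(3)).
\]
If $E$ is a module, this group is $\Ext^s(M,E)$ for $s>0$. For $s=0$ it is the group $\sHom(M,E)$ of maps modulo those that factor through a free module.

For $a\in\mathbb Z$, let
\[
\Phi_aM=\bigoplus_jM_{a+pj}=\Gamma_*\bigl(F_*(\cM(a))\bigr).
\]
Up to shifts, $F_*M$ is the sum of the MCM modules $\Phi_0M,\dots,\Phi_{p-1}M$. Also $\Phi_{a+p}M=(\Phi_aM)(1)$.

\begin{dfn}
An MCM module $M$ is \emph{normalized} if $M_j=0$ for $j<0$ and $H^{N-1}_{\fm}(M)_j=0$ for $j\geq0$.
\end{dfn}

The module $R$ is normalized. The condition passes to summands, and from $M$ to $\Phi_aM$ for $0\leq a<p$. If $M$ is normalized, local duality and minimality show that $G_0$ is generated in degrees $[0,N-2]$ and $G_1$ in degrees $[1,N-1]$.

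The \emph{reduced degrees} of $M$ are the numbers $b-3s/2$, where $b$ is the degree of a minimal generator of $G_s$. By definition, if they are all at most $\nu$, then
\begin{equation}\label{high}
\tExt^s(M,E)=0\quad\text{for every module $E$ concentrated in degrees }>\nu+3s/2.
\end{equation}
Below, $(2k+3s)/3$ is the phase shift in Toda's Gepner type stability conditions \cite{Tod}. We borrow this bookkeeping but use no stability condition.

\begin{lem}\label{window}
Let $M,M'$ be MCM modules without free summands, and let $\nu,\nu'$ be reduced degrees of $M,M'$ respectively. If $\tExt^s(M,M'(k))=0$ whenever $2k+3s<0$, then $\nu-\nu'\leq N/2$. If the vanishing also holds when $2k+3s=0$, then $\nu-\nu'<N/2$.
\end{lem}

\begin{proof}
The morphism complex of the two matrix factorizations has terms
\[
\mathcal H^s=\bigoplus_{\epsilon=0,1}G_{s+\epsilon}^\vee\otimes_SG'_\epsilon,
\]
and $H^s(\mathcal H)_k=\tExt^s(M,M'(k))$. Its differential has entries in $\fm$. Hence $\mathcal H\otimes_S\Bbbk$ has nonzero cohomology in a bidegree $(s,k)$ with $2k+3s=2(\nu'-\nu)$. Resolving $\Bbbk$ by the Koszul complex, we find $0\leq i\leq N$ with $H^{s+i}(\mathcal H)_{k-i}\neq0$. Thus $2(\nu'-\nu)+i\geq0$, with strict inequality in the second case.
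\end{proof}

\section{Differential operators and the tangent bundle}\label{ops}

\begin{lem}\label{gap}
There is a constant $\kappa=\kappa(N)>0$ such that $H^0(X,(\Sym^lT_X)(k))\neq0$ implies $l\leq\kappa k$.
\end{lem}

\begin{proof}
Let $\zeta$ and $H$ be the tautological and hyperplane classes on $\PP(T_X)$. In characteristic $0$, Theorem~\ref{hls} and \cite[Theorem~0.2]{BDPP} give a covering family of curves $Z$ with $\zeta\cdot Z<0$. Then $H\cdot Z>0$, and $(l\zeta+kH)\cdot Z\geq0$ whenever $l\zeta+kH$ is effective. This gives a constant for each cubic in characteristic $0$.

Now consider the parameter scheme of smooth cubics over $\mathbb Z[1/6]$. The covering family at a point of characteristic $0$ spreads out, after a generically finite base change, over an open subset of the closure of that point. Finitely many of these constructible sets cover the fiber over $\mathbb Q$. They therefore cover all but finitely many of the other fibers.
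\end{proof}

For vector bundles $\mathcal E,\mathcal E'$ on $X$, let $\Diff(\mathcal E,\mathcal E')$ be the space of global differential operators of order \emph{less than $p$}. It is left exact in each variable. Such an operator commutes with $p$-th powers, so it defines a linear map $F_*\mathcal E\to F_*\mathcal E'$. If its order is $l$, its symbol is a nonzero map $\mathcal E\to\mathcal E'\otimes\Sym^lT_X$. Lemma~\ref{gap} and \eqref{four} now give the following.

\begin{cor}\label{order}
A nonzero element of $\Diff(\cO(a),\cO(a+k))$ has order at most $\kappa k$. If $M,M'$ are normalized, a nonzero element of $\Diff(\cM(a),\cM'(a+k))$ has order at most $\kappa(k+N)$. In particular, these spaces vanish for $k<0$ and $k<-N$ respectively.
\end{cor}

Thus boundedly many such operators of bounded degree can be composed without reaching order $p$.

\section{Symbols in characteristic $p$}\label{symbols}

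Let $t_1,\dots,t_N$ and $\xi_1,\dots,\xi_N$ be two copies of the coordinates on $\Bbbk^N$. For a graded $\Bbbk[t]$-algebra $B$, the operator $w=\sum t_i\,\partial/\partial\xi_i$ acts on $B[\xi]/(\xi_1^p,\dots,\xi_N^p)$, and $w^p=0$. Set
\[
H^+(B)=\ker w/\im w^{p-1},\qquad H^-(B)=\ker w^{p-1}/\im w.
\]
The subscript $(c,l)$ denotes the part of degree $c$ in $B$ and degree $l$ in $\xi$. Each Jordan block of $w$ of size less than $p$ contributes its last vector to $H^+$ and its first vector to $H^-$. Blocks of size $p$, which we call \emph{free}, contribute nothing. We decompose tensor products of blocks as in \cite{HM}.

Let $\nabla(b,l)\subset\Bbbk[t,\xi]$ be the space of polynomials of bidegree $(b,l)$ invariant under all substitutions $\xi\mapsto\xi+\epsilon t$. For $b\geq l$ these are the sections of the line bundle of weight $(b,l,0,\dots,0)$ on the flag variety of $\mathrm{GL}_N$.

\begin{lem}\label{blocks}
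We have $H^+(\Bbbk[t])_{b,l}=0$ unless $0\leq b-l\leq p-2$, and $H^-(\Bbbk[t])_{b,l}=0$ unless $0\leq l-b\leq p-2$. The map $\nabla(b,l)\to H^+(\Bbbk[t])_{b,l}$ is surjective. There is an isomorphism $H^+(\Bbbk[t])_{b,l}\cong H^-(\Bbbk[t])_{l,b}$ that commutes with linear substitutions.
\end{lem}

\begin{proof}
Decompose according to the total degree $a_i$ in each pair $(t_i,\xi_i)$. For one pair, the part of degree $a\geq p-1$ is a free block, and any tensor product with a free block is free. The remaining pieces are $\bigotimes_i\Sym^{a_i}L$ with $a_i\leq p-2$, where $L=\langle t,\xi\rangle$ is the standard $\mathrm{SL}_2$-module. They are summands of tensor powers of $L$.

For $a\leq p-2$ we have $L\otimes\Sym^aL\cong\Sym^{a+1}L\oplus\Sym^{a-1}L$. By induction and Krull--Schmidt, each piece is a sum of $\mathrm{SL}_2$-modules $\Sym^rL$ with $r\leq p-2$ and a module all of whose blocks are free. The block $\Sym^rL$ starts at $l-b=r$ and ends at $l-b=-r$, and its last vector is invariant under $\xi\mapsto\xi+\epsilon t$. This proves the first two assertions.

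For the last, put $r=b-l$. The part of $\ker w^{r+1}/(\ker w^{r+1}\cap\im w)$ of bidegree $(l,b)$ maps isomorphically to $H^-_{l,b}$ by inclusion, and to $H^+_{b,l}$ by $w^r$.
\end{proof}

Restricting $t$ and $\xi$ to a subspace $W\subset\Bbbk^N$ commutes with $w$. We write $H_W^\pm$ for the groups formed on $W$.

\begin{lem}\label{detect}
\leavevmode
\begin{enumerate}
\item If $b,l=p+O(1)$, a class in $H^+(\Bbbk[t])_{b,l}$ that restricts to zero on a general $4$-dimensional subspace is zero.
\item If $b=p+O(1)$ and $l=2p+O(1)$, a class in $H^-(\Bbbk[t])_{b,l}$ that restricts to zero on a general $5$-dimensional subspace is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Vanishing on a subspace is a closed condition, so the class vanishes on every subspace of the given dimension.

Let $t',\xi'$ be dual coordinates. Pair truncated polynomials in $t,\xi$ with those in $t',\xi'$ by letting $t_i$ act as $\partial/\partial\xi_i'$ and $\xi_i$ as $-\partial/\partial t_i'$, and evaluating at $0$. The adjoint of $w$ is $-w$. The pairing is perfect on the pieces with all $a_i<p$, and the other pieces are free. So $H^-_{b,l}$ is dual to the group $H^+_{l,b}$ in the dual coordinates. Restriction to $W$ is adjoint to the inclusion of the polynomials that involve only the corresponding $\dim W$ pairs of dual coordinates.

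By Lemma~\ref{blocks}, it is now enough to prove the following. If $v=p+O(1)$ and $0\leq u-v\leq p-2$, then $\nabla(u,v)$ is spanned by polynomials that, after a linear change of coordinates, involve five pairs of variables; and four pairs suffice if $u=p+O(1)$.

For $b\leq a\leq p-2$, every hook length of $(a,b)$ is less than $p$. Hence $\nabla(a,b)$ is a simple $\mathrm{GL}_N$-module by Carter's criterion \cite[Chapter~5]{Mat}. It is therefore spanned by the translates of $t_1^{a-b}(t_1\xi_2-t_2\xi_1)^b$, which involves two pairs, or one if $b=0$. Multiplication of sections of dominant line bundles on a flag variety is surjective \cite[II.14.20]{Jan}. With $v_0=\min(v,p-2)$, this gives
\begin{align*}
\nabla(u,v)&=\nabla(v_0,v_0)\cdot\nabla(v-v_0,v-v_0)\cdot\nabla(u-v,0)\\
&=\nabla(v_0,v_0)\cdot\nabla(u-v_0,v-v_0).
\end{align*}
The first expression gives five pairs. The second gives four when $u-v_0$ is bounded.
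\end{proof}

\section{Polar sections of a cubic}\label{polar}

The partial derivatives of $f$ form a regular sequence, so $t_i\mapsto f_i$ makes $S$ a free $\Bbbk[t]$-module. Let $\gamma=(f_1:\dots:f_N)\colon X\to\PP^{N-1}$ be the Gauss map, which is finite, and let $X^*=\gamma(X)$.

\begin{lem}\label{nolines}
A general linear space of dimension at most $4$ in $\PP^{N-1}$ contains no line of $X^*$.
\end{lem}

\begin{proof}
This is a constructible condition on $f$ over $\mathbb Z[1/6]$, so we may work in characteristic $0$. Put $n=N-2\geq5$. Suppose that an irreducible family of lines in $X^*$ has dimension at least $2n-6$, which is the number of conditions for a line to lie in a given $\PP^4$. Let $Y$ be the variety it sweeps out.

On $X$ we have $\sum x_if_i=0$ and $\sum x_i\,df_i=0$. By generic smoothness, for general $y\in Y$ the fiber $\gamma^{-1}(y)$ therefore lies in $(\mathbb T_yY)^\perp$, where $\mathbb T_yY$ is the embedded tangent space.

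If $\dim Y\leq n-2$, the size of the family forces $Y=\PP^{n-2}$, since a variety of dimension $r$ contains at most a $(2r-2)$-dimensional family of lines, with equality only if it is linear. Then $Y$ lies in the image of $X\cap Y^\perp$, and $Y^\perp$ is a plane. This contradicts $n\geq5$.

Otherwise $(\mathbb T_yY)^\perp$ is a point or a line. The fiber $\gamma^{-1}(y)$ has at most two points, because the quadrics expressing $(f_1:\dots:f_N)=y$ cannot vanish on a whole line. A curve $Z\subset X$ lying over a general line of the family maps onto it with degree $2\deg Z$. So $Z$ is a line and the degree is $2$ (these are the lines of the second type of \cite{CG}). It follows that $Z=(\mathbb T_yY)^\perp$ for general $y\in\gamma(Z)$. Hence $\dim Y=n-1$, and only one line of the family passes through $y$. The family thus has dimension $n-2<2n-6$, a contradiction.
\end{proof}

For $W\subset\Bbbk^N$, let $S_W$ and $R_W$ be the quotients of $S$ and $R$ by the linear forms in $t$ that vanish on $W$. These rings are graded by $\deg x_i=1$, so that $\deg t_i=2$. We write $\mathrm T^l$ for the $l$-th symmetric power modulo the ideal of $p$-th powers.

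\begin{lem}\label{small}
Let $W$ be general of dimension $m$.
\begin{enumerate}
\item If $m=4$, $c=O(1)$ and $l=2p+O(1)$, then $H^-_W(R_W)_{c,l}=0$.
\item If $m=5$ and $c,l=2p+O(1)$, then $H^+_W(R_W)_{c,l}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The scheme $\Sigma=\operatorname{Proj}R_W$ is a complete intersection of dimension $m-2$. Let
\[
\cR=\ker\bigl(W^*\otimes\cO_\Sigma\to\cO_\Sigma(2)\bigr),\qquad
\cA=\cR(2)=\gamma^*\bigl(\Omega_{\PP W}(2)\bigr).
\]
The bundle $\Omega_{\PP W}(2)$ is globally generated, and its sections map the variety of pointed lines to the Grassmannian of lines. By Lemma~\ref{nolines}, the induced map on $\PP(\cA)$ is finite. Thus $\cA$ is ample.

On $\Sigma$, the complex with differentials $w,w^{p-1}$ is exact, and the kernels of $w$ are twists of the bundles $\mathrm T^l\cR$. Taking cohomology, the group in (1) embeds in $H^1((\mathrm T^{l+1}\cR)(c-2))$. Since $H^1(\cO_\Sigma(i))=0$ for all $i$, the group in (2) embeds in $H^2((\mathrm T^{l+p}\cR)(c-2p))$.

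Multiplication into $\mathrm T^{(m-1)(p-1)}\cR=\cO(2-2p)$ is a perfect pairing. By Serre duality, both cohomology groups are thus dual to groups
\[
H^1\bigl(\Sigma,(\mathrm T^j\cA)(c')\bigr),\qquad j=p+O(1),\quad c'=O(1).
\]
As $j<2p$, we have an exact sequence
\[
0\to F^*\cA\otimes\Sym^{j-p}\cA\to\Sym^j\cA\to\mathrm T^j\cA\to0.
\]
Ampleness gives $H^1((\Sym^j\cA)(c'))=0$. The bundle $\mathcal G=(\Sym^{j-p}\cA)(c')$ lies in a finite list. So Serre vanishing and the sequence $0\to F^*\cA\to\cO(2p)^m\to\cO(4p)\to0$ give $H^2(F^*\cA\otimes\mathcal G)=0$.

Both vanishing bounds are uniform in $f$, $W$ and $p$. Indeed, the pairs $(f,W)$ for which $\PP W$ contains no line of $X^*$ form a scheme of finite type over $\mathbb Z[1/6]$, over which $\Sigma$ is flat and $\cA$ is relatively ample.
\end{proof}

\begin{prop}\label{symb}
\leavevmode
\begin{enumerate}
\item $H^-(R)_{c,l}=0$ if $l-c\geq2p-C$.
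\item $H^+(R)_{c,l}=0$ if $c-l\leq C$ and $l\geq2p-C$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $c\geq0$. Fix a homogeneous basis of $S$ over $\Bbbk[t]$. It is also a basis of each $S_W$ over $\Bbbk[W]$. A class in $H^\pm(S)_{c,l}$ has components in groups $H^\pm(\Bbbk[t])_{b,l}$ with $2b\leq c$. By Lemma~\ref{blocks},
\[
H^+(S)_{c,l}=0\text{ if }c<2l,\qquad H^-(S)_{c,l}=0\text{ if }c<2(l-p+2).
\]
We use the long exact sequence of $0\to S(-3)\xrightarrow{f}S\to R\to0$.

In (1) we have $H^-(S)_{c,l}=0$. So $H^-(R)_{c,l}$ is the kernel of $f$ on $H^+(S)_{c+2p-5,\,l-p+1}$. If this contains a nonzero class $q$, then $c+2p-5\geq2(l-p+1)$. This forces $c\leq2C$ and $l=2p+O(1)$, and the components of $q$ have $b=p+O(1)$. For general $W$ of dimension $4$, the restriction of $q$ is killed by $f$. It therefore comes from $H^-_W(R_W)_{c,l}$, which is zero by Lemma~\ref{small}. Lemma~\ref{detect}(1) gives $q=0$.

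In (2) we have $H^+(S)_{c,l}=0$. So $H^+(R)_{c,l}$ is the kernel of $f$ on $H^-(S)_{c-1,l-1}$. A nonzero class there requires $c-1\geq2(l-p+1)$. This forces $c,l=2p+O(1)$, with components of degree $b=p+O(1)$. We conclude in the same way, using subspaces of dimension $5$.
\end{proof}

\section{The first Frobenius pushforward}\label{push}

\begin{thm}\label{first}
Let $M,M'$ be MCM modules whose $S$-resolutions have generators of bounded degree, and let $a\in\mathbb Z$.
\begin{enumerate}
\item For $k\leq C$, the map $\Diff(\cM(a),\cM'(a+k))\to\sHom(\Phi_aM,\Phi_{a+k}M')$ is bijective.
\item For $k\leq p+C$ and $s<0$, we have $\tExt^s(\Phi_aM,\Phi_{a+k}M')=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Put
\[
h^s(M,M')_k=\bigoplus_{a=0}^{p-1}\tExt^s(\Phi_aM,\Phi_{a+k}M').
\]
This is the degree $k$ part of the Tate cohomology of $M,M'$ over $R^p$. It vanishes for $k\ll0$, and $h^{s-2}_k=h^s_{k-3p}$.

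\emph{The case $M=M'=R$.} Let $\mathcal D$ be the graded module of $S^p$-linear maps $S\to R$ of all degrees. It is free over $R$ on the operators $\partial^\alpha$ with all $\alpha_i<p$. Let $v(\delta)=\delta\circ f$. The $R^p$-module $R$ corresponds to the factorization $(f,f^{p-1})$ of $f^p$ on $S$. Hence
\[
h^0_k=(\ker v/\im v^{p-1})_k,\qquad
h^{-1}_k=(\ker v^{p-1}/\im v)_{k-3(p-1)}.
\]
The order filtration on $\mathcal D$ has associated graded module $R[\xi]/(\xi_1^p,\dots,\xi_N^p)$, and $v$ induces $w$. A symbol of bidegree $(c,l)$ belongs to an operator of order $l$ and degree $c-l$. We apply Proposition~\ref{symb} with $C+3$ in place of $C$.

Let $k\leq p+C$. By Proposition~\ref{symb}(1), we can lower the order of any $\delta\in\mathcal D_{k-3(p-1)}$ modulo $\im v$ until either $\delta=0$ or $w^{p-1}$ does not kill its symbol. This shows that $h^{-1}_k=0$. It also shows that a nonzero element of $(\im v^{p-1})_k$ has its symbol in $\im w^{p-1}$, so its order is at least $2(p-1)-k$.

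Now let $k\leq C$ and put $l_1=2p-C-3$. Let $E\subset(\ker v)_k$ consist of the operators of order less than $l_1$. By Proposition~\ref{symb}(2), $E$ and $(\im v^{p-1})_k$ span $(\ker v)_k$. Nonzero elements of the second space have order greater than $l_1$. Therefore
\[
(\ker v)_k=E\oplus(\im v^{p-1})_k,
\]
and no element of $(\ker v)_k$ has order exactly $l_1$.

It follows that $E\theta\subset E$, where $\theta=\sum x_i\partial_i$. Thus $E=\bigoplus_aEe_a$, where $e_a=1-(\theta-a)^{p-1}$ is the projection onto the degrees congruent to $a$ modulo $p$. Write $R[1/x_1]=A[x_1^{\pm1}]$, with $A$ the part of degree $0$. On this ring, an element of $(\ker v)_ke_a$ has the form $\delta_A\otimes x_1^ke_a$, where $\delta_A$ is the corresponding operator $\cO(a)\to\cO(a+k)$ in this chart. Its order is $\operatorname{ord}\delta_A+p-1$. So $Ee_a$ consists of the operators $\cO(a)\to\cO(a+k)$ of order at most $p-C-3$. By Corollary~\ref{order}, this is all of $\Diff(\cO(a),\cO(a+k))$.

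This proves (1). In particular $h^0_k=0$ for $k<0$, and (2) follows by periodicity. Enlarging $C$, we obtain the theorem for free modules.

\emph{The general case.} Suppose first that $M'$ is free, $s<0$ and $k\leq p+C$. By the first sequence in \eqref{four}, $h^s(M,M')_k$ vanishes if the three groups
\[
h^s(\bar G_0,M')_k,\qquad h^{s-1}(\bar G_1,M')_k,\qquad
h^{s-2}(M(-3),M')_k=h^s(M,M')_{k+3-3p}
\]
do. So (2) follows by induction on $k$, starting from $k\ll0$. The same argument, with the second sequence in \eqref{four} applied to $M'$, gives (2) in general.

All syzygies in \eqref{four} have resolutions of bounded degree, so (2) applies to them. Hence $h^0(-,-)_k$ is left exact on the presentation $\bar G_1\to\bar G_0\to M$ and on the copresentation $M'\to\bar G'_{-1}\to\bar G'_{-2}$. The same holds for $\Diff$, so (1) follows from the free case.
\end{proof}

\begin{cor}\label{phase}
Let $M,M'$ be summands of $\Phi_aL$ and $\Phi_{a'}L'$, where $L,L'$ are normalized and $|a-a'|\leq C$. Then $\tExt^s(M,M'(k))=0$ if $2k+3s<0$. If $a'<a-N$, this also holds when $2k+3s=0$.
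\end{cor}

\begin{proof}
By periodicity we may assume that $s=-1$ and $k\leq1$, or that $s=0$ and $k\leq0$. The group is a summand of $h^s(L,L')_{pk+a'-a}$. Apply Theorem~\ref{first} and Corollary~\ref{order}.
\end{proof}

\section{Choosing a twist}\label{twist}

For $0\leq\lambda\leq p-2$, let $\cC_\lambda$ be the class of non-free indecomposable summands of the modules $\Phi_\lambda L$ and $\Phi_{\lambda+1}L$, with $L$ normalized. In Section~\ref{between} we need two further properties of this class. We obtain them by choosing $\lambda$ suitably.

Let $\cK$ be the function field of $X$, and let $\eta$ be its generic point. For MCM modules $M,M'$ without free summands, let $P(M,M')$ be the space of maps that factor through a free module. Set
\[
\fN(M,M')=\ker\Bigl(\cK\otimes_\Bbbk\sHom(M,M')\to
\Hom_\cK(\cM_\eta,\cM'_\eta)\big/\cK\cdot P(M,M')\Bigr).
\]
We extend this definition to all MCM modules by discarding free summands. The spaces $\fN$ form an ideal in the stable category with scalars extended to $\cK$.

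\begin{lem}\label{nilp}
Let $\alpha_1,\dots,\alpha_N$ be composable stable maps between normalized modules, with each $1\otimes\alpha_i$ in $\fN$. Then their composite is stably zero.
\end{lem}

\begin{proof}
We may assume that the modules have no free summands. Every map from such a module to a twist of $R$ lands in $\fm$. So an element of $P(M,M')$ has image in $\fm M'$. A composite of $N$ such maps has image in degrees at least $N$, and is therefore zero, since its source is generated in degrees at most $N-2$. At $\eta$, a representative of each $\alpha_i$ is a $\cK$-linear combination of such maps. The composite of these representatives vanishes at $\eta$, and hence everywhere.
\end{proof}

\begin{prop}\label{good}
There is a $\lambda\geq0$, bounded in terms of $N$, such that:
\begin{enumerate}
\item $\fN(M,M')=0$ for all $M,M'\in\cC_\lambda$;
\item the reduced degrees of all modules in $\cC_\lambda$ lie in one interval $[\nu_0,\nu_1]$ with $\nu_1-\nu_0<N/2$.
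\end{enumerate}
\end{prop}

\begin{proof}
We first find a constant $B=B(N)\geq N$ with the following property:
\begin{quote}
$(*)$ If (1) fails for $\lambda$, then multiplication by any form of degree $2B$ lies in $\fN(\Phi_{\lambda-B}R,\Phi_{\lambda+B}R)$.
\end{quote}
By Theorem~\ref{first}, elements of $\fN$ in bounded degrees are differential operators on a base change of $X$. The field of scalars is $\cK$, with its $\Bbbk$-structure twisted by Frobenius. Call an operator $\cO(a)\to\cO(a')$ over this field \emph{null on $[a,a']$} if it lies in $\fN$.

If (1) fails, there is a nonzero operator in $\fN$ between twists of normalized modules. Composing with the maps in \eqref{four}, we get a nonzero operator $\delta$ that is null on some $[a,a']$, with $a,a'=\lambda+O(1)$. Its order is bounded. The operators $x_i\delta x_j-x_j\delta x_i$ are null on $[a-1,a'+1]$ and have smaller order. They all vanish only if $\delta$ has order $0$. After boundedly many steps, we obtain a nonzero form $r$ that is null on such an interval.

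The derivations $H=f_j\partial_k-f_k\partial_j$ of $R$ have degree $1$, and span the tangent space of the cone away from its vertex. If $r$ is null on $[a,a']$, then
\[
x_iH(r)=H\circ r\circ x_i-x_i\circ r\circ H-rH(x_i)
\]
is null on $[a-1,a'+1]$. At each point of $X$, the multiplicity of $r$ is at most $3\deg r<p$. If it is positive, some $x_iH(r)$ has smaller multiplicity there. After boundedly many steps, the null forms therefore have no common zero on $X$. They then generate all forms of sufficiently large bounded degree. Multiplying by monomials on both sides gives $(*)$.

Put $\lambda_i=(2i-1)B$. Suppose that (1) fails for $N$ consecutive values of $i\in[1,2N]$. By $(*)$ and Lemma~\ref{nilp}, multiplication by $x_1^{2NB}$ is a stably zero map $\Phi_aR\to\Phi_{a+2NB}R$ for some $a$. This contradicts Theorem~\ref{first}. So (1) holds for two of the numbers $\lambda_1,\dots,\lambda_{2N}$, say $\lambda<\lambda'$.

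Let $[\nu_0,\nu_1]$ and $[\nu_0',\nu_1']$ be the smallest intervals containing the reduced degrees for $\cC_\lambda$ and $\cC_{\lambda'}$. Both classes are nonempty, because $\sHom(\Phi_aR,\Phi_aR)\neq0$ by Theorem~\ref{first}. Since $\lambda'-\lambda\geq2N$, Corollary~\ref{phase} and Lemma~\ref{window} give
\[
\nu_1-\nu_0'\leq N/2,\qquad\nu_1'-\nu_0<N/2.
\]
Adding these, we see that one of the two intervals has length less than $N/2$.
\end{proof}

\section{Differential operators between Frobenius summands}\label{between}

Fix $\lambda$ as in Proposition~\ref{good}, and write $\cC=\cC_\lambda$. Let $I\subset\Diff(\cM(a),\cM'(a+k))$ be the space of operators $\delta\circ\iota$, where $\iota\colon M\to\bar G_{-1}$ is the linear map in \eqref{four} and $\delta$ is an operator of order less than $p$.

\begin{thm}\label{linear}
For $M,M'\in\cC$, $a\in\mathbb Z$ and $k\in\{0,-1\}$, the natural map
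\[
\sHom(M,M'(k))\to\Diff(\cM(a),\cM'(a+k))/I
\]
is bijective. Both sides vanish if $k=-1$.
\end{thm}

As in \cite{HLS}, which builds on \cite{BR}, we write $\Sym^lT_X$ as a Schur functor of the cotangent bundle. Let $l\geq1$ be bounded and let $\mu=(l^{N-3})$. Since $\Omega_X(1)$ has rank $N-2$ and determinant $\cO(1)$, we have $\Sch_\mu(\Omega_X(1))=\Sym^lT_X$. Put $V=S_1$. By the Euler and conormal sequences, $\Omega_X(1)$ is the cohomology on $X$ of the complex
\[
R(-2)\xrightarrow{df}V\otimes R\to R(1),
\]
placed in degrees $-1,0,1$. As $p>|\mu|$, we may apply $\Sch_\mu$ to this complex. The result is a complex $K$ of free modules that represents $\Sym^lT_X$ on $X$.

The complex $K$ is the total complex of a double complex $K^{i,j}$ with $0\leq i,j\leq N-3$. Here $K^{i,j}$ is a sum of copies of $R(i-2j)$ in cohomological degree $i-j$, and $K^{0,0}=\Sch_\mu V\otimes R$. For fixed $j$ we get the complex $E_j\otimes_SR[j]$, where
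\[
E_j=\Sch_{\mu_j}\bigl(V\otimes S\to S(1)\bigr)(-2j),\qquad
\mu_j=\bigl(l^{N-3-j},(l-1)^j\bigr).
\]

\begin{lem}\label{bott}
We have $H^i(E_j)=0$ for $0<i<N-3-j$. The image of $H^0(E_0)$ in $\Gamma_*(\Sym^lT_X)$ is generated by products of $l$ sections of $T_X(1)$.
\end{lem}

\begin{proof}
The graded pieces of $H^i(E_j)$ are the groups $H^i(\PP^{N-1},\Sch_{\mu_j}(\Omega(1))(m))$. These are the cohomology groups of the line bundles of weight $(m,\mu_j,0,0)$ on the flag variety.

If $m\geq l$, the weight is dominant and Kempf vanishing applies \cite[II.4.5]{Jan}. Suppose that $m<l$ and $r=N-3-j>0$. The line bundle descends to the partial flag variety whose first two blocks have sizes $1$ and $r$. Merging these blocks gives a $\PP^r$-bundle, on whose fibers the line bundle has degree $m-l<0$. So there is no cohomology in degrees less than $r$.

In particular, $H^0(E_0)$ comes only from $m\geq l$. By \cite[II.14.20]{Jan}, it is generated by products of $l$ sections of weight $(1^{N-2},0,0)$. These restrict on $X$ to sections of $\Omega_X^{N-3}(N-2)=T_X(1)$.
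\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
Let $D_l$ be the graded module whose degree $i$ part consists of the operators $\cO(a-i)\to\cM'(a+k)$ of order at most $l$, with $R$ acting by precomposition. Then $D_0=M'(k)$, and $\Hom(M,D_l)$ is the space of operators $\cM(a)\to\cM'(a+k)$ of order at most $l$. By Lemma~\ref{gap}, the right side in the theorem is $\sHom(M,D_l)$ for some bounded $l$. So it suffices to prove
\begin{equation}\label{goal}
\tExt^r(M,D_l/D_{l-1})=0\qquad\text{for $r\leq0$ and bounded $l\geq1$}.
\end{equation}
The last assertion of the theorem then follows from Corollary~\ref{phase}.

Taking symbols embeds $D_l/D_{l-1}$ in $\Gamma=\Gamma_*(\Sym^lT_X\otimes\cM'(k))$. Let $Q$ be the cokernel, and let $K'=K\otimes_RM'(k)$. The terms of $K'$ have depth $N-1$ and lie in degrees at least $-(N-3)$. Hence the local cohomology of $K'$ vanishes in degrees at most $1$, and $\tau_{\leq0}K'=\Gamma$.

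\emph{Step 1: degrees of the error terms.} Filter $K'$ by $j$, and resolve $M'$ over $S$ by $G_1'\to G_0'$. This filters $H^s(K')$ by subquotients of the modules
\[
H^i(E_j)\otimes_SG'_\epsilon(k),\qquad s=i-j-\epsilon,\quad\epsilon\in\{0,1\}.
\]
Let $s\geq0$. The only term with $i=0$ is $H^0(E_0)\otimes G_0'(k)$. Its image in $\Gamma$ consists of symbols of global operators. This follows from Lemma~\ref{bott}, since each section of $T_X(1)$ lifts to a first-order operator $\cO(b)\to\cO(b+1)$ for every $b$, the obstruction lying in $H^1(\cO(1))=0$.

In every other nonzero term we have $i+j\geq N-3$, by Lemma~\ref{bott}. Such a term is concentrated in degrees at least
\[
2j-i+\nu_0+\frac{3\epsilon}2
=\frac{i+j}2+\nu_0-\frac{3s}2
\geq\frac N2+\nu_0-\frac{3(s+1)}2
>\nu_1-\frac{3(s+1)}2.
\]
The last inequality is Proposition~\ref{good}(2). By \eqref{high}, for $r\leq0$ we get
\[
\tExt^{r-1}(M,Q)=0,\qquad\tExt^{r-1}(M,\tau_{\geq1}K')=0.
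\]
We therefore have injections
\begin{equation}\label{inj}
\tExt^r(M,D_l/D_{l-1})\hookrightarrow\tExt^r(M,\Gamma)\hookrightarrow\tExt^r(M,K').
\end{equation}

\emph{Step 2: the terms of $K'$.} The term $K^{i,j}$ contributes to $\tExt^r(M,K')$ through
\[
\tExt^{r+j-i}\bigl(M,M'(k+i-2j)\bigr).
\]
We have $2(k+i-2j)+3(r+j-i)=2k+3r-i-j$. By Corollary~\ref{phase}, the contribution vanishes unless $k=r=i=j=0$. This proves \eqref{goal} except when $k=r=0$.

\emph{Step 3: the case $k=r=0$.} Let $K''$ be the quotient complex of $K'$ formed by the terms with $i=0$. By Step 2, $\tExt^0(M,K')\to\tExt^0(M,K'')$ is injective. On $X$, the complex $K''$ resolves $\Sch_\mu\mathcal P\otimes\cM'$, where
\[
\mathcal P=\operatorname{coker}(\cO(-2)\to V\otimes\cO)\supset\Omega_X(1).
\]
The corresponding resolution of $\Sch_\mu\mathcal P$ has length $N-3$, and shows that $H^0(\Sch_\mu\mathcal P)=\Sch_\mu V$.

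Let $\sigma\colon M\to\Gamma$ be a map. By Corollary~\ref{phase}, $\Ext^j(M,M'(-2j))=0$ for $j\geq1$. So the induced morphism $M\to K''$ lifts to a map $g\colon M\to\Sch_\mu V\otimes M'$. Choose maps $\alpha_i\colon M\to M'$ that give a basis of $\sHom(M,M')$, and write
\[
g\equiv\sum_ig_i\otimes\alpha_i\pmod{\Sch_\mu V\otimes P(M,M')},\qquad g_i\in\Sch_\mu V.
\]
Since $g$ lifts $\sigma$, its image in
\[
(\Sch_\mu\mathcal P/\Sym^lT_X)_\eta\otimes_\cK\Hom_\cK(\cM_\eta,\cM'_\eta)
\]
is zero. By Proposition~\ref{good}(1), the $\alpha_i$ are $\cK$-linearly independent modulo $\cK\cdot P(M,M')$. So each $g_i$ lies in the subbundle $\Sym^lT_X$ at $\eta$, and hence everywhere. But $H^0(\Sym^lT_X)=0$ by Lemma~\ref{gap}. Thus all $g_i$ vanish, and $\sigma$ maps to zero in $\tExt^0(M,K'')$. By \eqref{inj}, $\sigma$ is stably zero, and \eqref{goal} follows.
\end{proof}

\begin{cor}\label{eps}
Fix $a$. For $M,M'\in\cC$ there are linear maps
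\[
\varepsilon\colon\Diff(\cM(a),\cM'(a))\to\sHom(M,M')
\]
with kernel $I$ that preserve identities and composition.
\end{cor}

\begin{proof}
Theorem~\ref{linear} writes each operator as a linear map plus an element of $I$, and defines $\varepsilon$. The spaces $I$ are closed under composition on the left with operators. They are also closed under composition on the right with linear maps, because every map from $M$ to a free module factors through $\iota$. Multiplicativity follows.
\end{proof}

\section{Failure of finite $F$-representation type}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M\in\cC$ and $a\in\{\lambda,\lambda+1\}$. Theorem~\ref{first} and Corollary~\ref{eps} give a ring homomorphism
\[
\varepsilon\colon\sHom(\Phi_aM,\Phi_aM)\to\sHom(M,M).
\]
The target is a nonzero local ring. Decompose $\Phi_aM$ into indecomposables. Exactly one of the resulting idempotents is sent to $1$. The corresponding summand $M^{(a)}$ is not free, so it lies in $\cC$.

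We claim that $M^{(a)}$ determines both $a$ and the isomorphism class of $M$. Suppose that $M^{(a)}\cong M'^{(a')}$ with $a\geq a'$. By Theorem~\ref{first}, there are operators
\[
\delta\colon\cM(a)\to\cM'(a'),\qquad\delta'\colon\cM'(a')\to\cM(a)
\]
with $\varepsilon(\delta'\delta)=1$. If $a'=a-1$, then $\delta\in I$ by Theorem~\ref{linear}. This gives $\delta'\delta\in I$, a contradiction. Hence $a'=a$ and $\varepsilon(\delta')\varepsilon(\delta)=1$. As $M$ and $M'$ are non-free and indecomposable, they are isomorphic.

Start with a non-free indecomposable summand of $\Phi_\lambda R$, and apply the two operations $M\mapsto M^{(a)}$ a total of $e-1$ times. This produces $2^{e-1}$ pairwise non-isomorphic normalized modules, each of which is a summand of $F^e_*R$ up to shift. A nonzero module has fewer than $N$ normalized twists, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{notsimple}]
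Strong $F$-regularity is standard, and we recall the argument. Let $j$ be maximal with $f^j\notin\fm^{[p]}$. If $j\leq p-2$, differentiating $f^{j+1}$ shows that $(f_1,\dots,f_N)\supset\fm^{N+1}$ kills $f^j$ in $S/\fm^{[p]}$. This forces $3j\geq N(p-1)-N$, which is impossible. So $f^{p-1}\notin\fm^{[p]}$. Its degree is less than the socle degree $N(p-1)$, so $x_if^{p-1}\notin\fm^{[p]}$ for some $i$. As $R[1/x_i]$ is regular, $R$ is strongly $F$-regular by the criterion of \cite{Gla}.

Recall that $D_R=\bigcup_e\End_{R^{p^e}}(R)$, with maps of all degrees \cite[Section~2]{SVdB}. Let $\phi\colon R\to R^p\subset R$ be a Frobenius splitting. If $D_R$ is simple, we can write $1=\sum\alpha_i\phi\beta_i$, where all the $\alpha_i,\beta_i$ are $R^{p^e}$-linear for some $e\geq1$. Taking the part of degree $0$, we may assume that they are homogeneous. This identity makes $F^e_*R$ a summand of a sum of shifts of $F^{e-1}_*R$. Applying $F_*$ repeatedly, we see that the same holds for all higher pushforwards. So $R$ has FFRT, contradicting Theorem~\ref{main}.
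\end{proof}

\begin{rem}\label{limits}
The full hypothesis $\dim X\geq5$ is needed for Lemma~\ref{nolines}. In lower dimension, a general $\PP^4$ contains images of lines of the second type, and the bundle $\cA$ of Lemma~\ref{small} is no longer ample. The bound $p_0(N)$ is not explicit because Lemmas~\ref{gap}, \ref{nolines} and \ref{small} use spreading out and Serre vanishing.
\end{rem}

\begin{quest}
Does Theorem~\ref{main} hold for cubic threefolds and fourfolds? Does it hold in every characteristic?
\end{quest}

\begin{thebibliography}{BDPP}

\bibitem[AK]{AK} K.~Alhazmy and M.~Katzman, \emph{FFRT properties of hypersurfaces and their $F$-signature}, arXiv:1703.00442.

\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

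\bibitem[BR]{BR} P.~Br\"uckmann and H.-G.~Rackwitz, \emph{$T$-symmetrical tensor forms on complete intersections}, Math. Ann. 288 (1990).

\bibitem[Buc]{Buc} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Amer. Math. Soc., 2021.

\bibitem[CG]{CG} C.~H.~Clemens and P.~A.~Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

\bibitem[Eis]{Eis} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[Gla]{Gla} D.~Glassbrenner, \emph{Strong $F$-regularity in images of regular rings}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[HLS]{HLS} A.~H\"oring, J.~Liu and F.~Shao, \emph{Examples of Fano manifolds with non-pseudoeffective tangent bundle}, J. London Math. Soc. 106 (2022); arXiv:2003.09476.

\bibitem[HM]{HM} C.~Han and P.~Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. 214 (1993).

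\bibitem[HO]{HO} N.~Hara and R.~Ohkawa, \emph{The FFRT property of two-dimensional normal graded rings and orbifold curves}, Adv. Math. 370 (2020).

\bibitem[Hsi]{Hsi} J.-C.~Hsiao, \emph{A remark on bigness of the tangent bundle of a smooth projective variety and $D$-simplicity of its section rings}, J. Algebra Appl. 14 (2015).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Mal21]{Mal21} D.~Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity}, Algebra Number Theory 15 (2021).

\bibitem[Mal23]{Mal23} D.~Mallory, \emph{Finite $F$-representation type for homogeneous coordinate rings of non-Fano varieties}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023), Art.~21.

\bibitem[Mat]{Mat} A.~Mathas, \emph{Iwahori--Hecke algebras and Schur algebras of the symmetric group}, Amer. Math. Soc., 1999.

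\bibitem[Smi]{Smi} K.~E.~Smith, \emph{The $D$-module structure of $F$-split rings}, Math. Res. Lett. 2 (1995).

\bibitem[SVdB]{SVdB} K.~E.~Smith and M.~Van den Bergh, \emph{Simplicity of rings of differential operators in prime characteristic}, Proc. London Math. Soc. 75 (1997).

\bibitem[Tod]{Tod} Y.~Toda, \emph{Gepner type stability conditions on graded matrix factorizations}, Algebr. Geom. 1 (2014).

\bibitem[TT]{TT} S.~Takagi and R.~Takahashi, \emph{$D$-modules over rings with finite $F$-representation type}, Math. Res. Lett. 15 (2008).

\end{thebibliography}
\end{document}
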